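# Bounded domains with compact quotients and one smooth boundary point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bounded domains $\Omega\subset\mathbb C^n$ which cover a compact complex manifold and whose boundary is a smooth hypersurface near a single point. Nothing is assumed about the Levi form or about the rest of the boundary.

Our first result is that $\Omega$ is the product of a bounded symmetric domain of positive dimension and a complex manifold. If the boundary is Levi uniform and 2-nondegenerate at the given point, then $\Omega$ itself is symmetric.

Our second result, from which the first is derived, describes every bounded domain with a cocompact automorphism group and a smooth boundary point as a Siegel domain of the third kind. Its fibers are balls, and their variation is governed by Ebenfelt's third order tensor. In particular, a simply connected domain of this kind in $\mathbb C^2$ is biholomorphic to the ball or the bidisc.

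## 0. Introduction

### 0.1. A brief history

A bounded domain $\Omega\subset\mathbb C^n$ is said to *cover a compact manifold* if a discrete group of its automorphisms acts freely with compact quotient. Bounded symmetric domains have this property, and so do many domains with wild boundaries. A basic problem is to determine how much boundary regularity forces symmetry.

By the theorem of Wong [W] and Rosay [Ro], such a domain is the ball as soon as it has one strictly pseudoconvex boundary point. Frankel [F1] proved that it is symmetric if it is convex, and Zimmer [Z] proved that it is the ball if the whole boundary is $C^{1,1}$. There are related results for piecewise smooth boundaries [P], [FW], and for smoothly bounded domains in complex surfaces [CFKW]. Kollár and Pardon [KP] asked whether a semialgebraic domain with a compact quotient must be symmetric. (We recall a 2026 announcement of a positive answer by OpenAI. We have not been able to consult it, and we do not use it.)

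Among these results, only the Wong–Rosay theorem has a local hypothesis, and it requires a nondegenerate Levi form. This leaves the following question, which to our knowledge has been open even for $n=2$:

*What can be said about $\Omega$ if it has just one smooth boundary point, with arbitrary Levi form?*

The difficulty is caused by the complex leaves in a Levi degenerate boundary. Rescaling at the boundary does not magnify the directions along a leaf. It therefore sees only a part of $\Omega$, and the leaf may run into a portion of the boundary about which nothing is known.

We answer the question by means of the idea of Ebenfelt [E]: where the Levi form is degenerate of constant rank, one should supplement it by a third order tensor along its nullspace. We integrate this tensor to a holomorphic map $\tau$ from a leaf to the Siegel upper half-space. This map determines a model domain, which replaces the ball of the Wong–Rosay theorem. The main work is to continue $\tau$, together with the model, beyond the smooth part of the boundary.

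Several ingredients have precedents. The rescaling method is that of Pinchuk [P] and Frankel [F1]. Quadratic models along a Levi leaf are studied in [GKS]. Mok [M] combined bounded holomorphic functions, Fatou's theorem and recurrence in the case of symmetric domains. Our reduction of a space of maps to finitely many parameters follows the pattern of Kuranishi's method.

The results are stated in §0.2 and illustrated in §0.3. After the preliminaries of §1, we construct the model and embed it in $\Omega$ in §2. In §3 we study deformations of its fibers, and in §4 we carry out the continuation. The splitting theorem is proved in §5, and §6 contains some remarks.

### 0.2. The main results

We call $p\in\partial\Omega$ a *smooth boundary point* if, near $p$, the set $\partial\Omega$ is a $C^\infty$ real hypersurface $M$. Following [E], $M$ is *Levi uniform of rank $r$* at $p$ if its Levi form has rank $r$ near $p$. Such points are dense in $M$.

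At a Levi uniform point, the Levi nullspaces $\mathfrak N\subset T^{1,0}M$ form a bundle of rank $k=n-1-r$. Let $\theta$ be a nonvanishing real form on $M$ which annihilates $T^{1,0}M$. Up to a constant factor, the third order tensor of [E, §1] is
$$
\psi_3(\bar L,\bar L',L'')=\langle\theta,[\bar L,[\bar L',L'']]\rangle,\qquad \bar L,\bar L'\in T^{0,1}M,\quad L''\in\mathfrak N .
$$
We put
$$
\nu(p)=\dim\{L''\in\mathfrak N_p:\psi_3(\cdot,\cdot,L'')=0\}.
$$
For $k\geq1$, the condition $\nu(p)=0$ means that $M$ is 2-nondegenerate at $p$ [E, Proposition 1.19].

**Theorem 1.** *Let $\Omega\subset\mathbb C^n$ be a bounded domain which covers a compact manifold and has a smooth boundary point. Then $\Omega$ is biholomorphic to $D\times\Omega_1$, where $D$ is a bounded symmetric domain of positive dimension and $\Omega_1$ is a complex manifold, possibly a point.*

*If $\partial\Omega$ is Levi uniform of rank $r$ at $p$, the splitting can be chosen so that $\dim D\geq r+1$ and $\dim\Omega_1\leq\nu(p)$. In particular, $\Omega$ is symmetric if $\partial\Omega$ is also 2-nondegenerate at $p$.*

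Theorem 1 rests on a structure theorem which does not involve a discrete group. Let $\mathfrak H_r$ be the space of complex symmetric $r\times r$ matrices with positive definite imaginary part. For $\tau\in\mathfrak H_r$ and $z\in\mathbb C^r$, put
$$
Q_\tau(z)=(\operatorname{Im}z)^t(\operatorname{Im}\tau)^{-1}\operatorname{Im}z .
$$
For a complex manifold $Y$ and a holomorphic map $\tau:Y\to\mathfrak H_r$, put
$$
\mathcal D(Y,\tau)=\{(y,z,w)\in Y\times\mathbb C^r\times\mathbb C:\operatorname{Im}w>Q_{\tau(y)}(z)\}.
$$
When $r=0$, this is the product of $Y$ and a half-plane.

**Theorem 2.** *Let $\Omega\subset\mathbb C^n$ be a bounded domain such that $\Omega/\operatorname{Aut}(\Omega)$ is compact. Suppose that $\partial\Omega$ is smooth and Levi uniform of rank $r$ at $p$. Then*
$$
\Omega\cong\mathcal D(Y,\tau),
$$
*where $Y$ is a connected complex manifold of dimension $n-1-r$ and $\tau:Y\to\mathfrak H_r$ is holomorphic. Moreover, $\dim\ker d\tau(y_0)=\nu(p)$ at some point $y_0\in Y$.*

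**Corollary 3.** *Let $\Omega\subset\mathbb C^n$ be a bounded domain such that $\Omega/\operatorname{Aut}(\Omega)$ is compact.*

(i) *If $\operatorname{Aut}(\Omega)$ is discrete, then $\Omega$ has no smooth boundary point.*

(ii) *If $n=2$ and $\Omega$ has a smooth boundary point, then $\Omega$ is biholomorphic to the ball or to the product of the disc and a Riemann surface. If $\Omega$ is also simply connected, it is the ball or the bidisc.*

(iii) *If $n=3$, $\Omega$ covers a compact manifold, and $\partial\Omega$ is Levi uniform of rank 1 and 2-nondegenerate at some point, then $\Omega$ is biholomorphic to the tube over the interior of the forward light cone.*

### 0.3. Examples

**Example 0.3.1.** For $Y=\mathfrak H_r$ and $\tau=\mathrm{id}$, the domain $\mathcal D(Y,\tau)$ is $\mathfrak H_{r+1}$. It has compact quotients, and the smooth part of its boundary is Levi uniform of rank $r$ and 2-nondegenerate. For $r=1$ it is the domain in Corollary 3(iii), whose boundary is the model hypersurface of [E].

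**Example 0.3.2.** Let $Y$ be any bounded domain which covers a compact manifold. Then $\mathbb B^{r+1}\times Y$ satisfies the hypotheses of Theorem 1, with $\nu(p)=\dim Y$. Thus the factor $\Omega_1$ cannot be omitted.

**Example 0.3.3.** The universal cover of a Kodaira fibration is a bounded domain in $\mathbb C^2$, by Bers' simultaneous uniformization. Its automorphism group is discrete [S]. By Corollary 3(i), no bounded realization of it has a smooth boundary point.

## 1. Preliminaries

Throughout §§1–4, $\Omega$ is as in Theorem 2, $\Gamma=\operatorname{Aut}(\Omega)$, and $K\subset\Omega$ is a compact set with $\Gamma K=\Omega$. We use the following variant of the Carathéodory distance, and its infinitesimal form:
$$
d(x,x')=\sup_h|h(x)-h(x')|,\qquad \|v\|=\sup_h|dh(v)|. \tag{1.1}
$$
Here $h$ ranges over the holomorphic functions on $\Omega$ with $|h|\leq1$.

The metric $d$ is $\Gamma$-invariant, induces the usual topology, and dominates a multiple of the Euclidean distance. Since $\Gamma K=\Omega$, there is $\epsilon_0>0$ such that all closed $d$-balls of radius $2\epsilon_0$ are compact. Hence $d$ is complete. For the same reason the Kobayashi distance is complete. Consequently its closed balls are compact, and $\Omega$ is taut and pseudoconvex (see [Ko]).

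For $a,b\in\mathbb R^r$, $c\in\mathbb R$ and $t>0$, the maps
$$
\begin{aligned}
T_{a,b,c}(y,z,w)&=(y,\ z+\tau(y)a+b,\ w+2a^tz+a^t\tau(y)a+c),\\
\delta_t(y,z,w)&=(y,\ tz,\ t^2w)
\end{aligned}\tag{1.2}
$$
are automorphisms of $\mathcal D(Y,\tau)$. They generate a simply connected group $P$, whose multiplication does not depend on $(Y,\tau)$. The $T_{a,b,c}$ form a Heisenberg group $N\subset P$.

The group $P$ acts simply transitively on each fiber $\mathcal D_\tau=\{\operatorname{Im}w>Q_\tau(z)\}$. The substitution $w'=w+\frac i2z^t(\operatorname{Im}\tau)^{-1}z$ turns the defining inequality into $\operatorname{Im}w'>\frac12z^*(\operatorname{Im}\tau)^{-1}z$. Thus $\mathcal D_\tau$ is biholomorphic to the ball $\mathbb B=\mathbb B^{r+1}$, by a map which sends $(0,w)$ to $(0,(w-i)/(w+i))$.

We write elements of $P$ as $g=T_{a,b,c}\delta_t$, and put $u=t^2$. The orbit map $g\mapsto g(0,i)$ is given by
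$$
z=\tau a+b,\qquad w=c+iu+a^t\tau a. \tag{1.3}
$$
We denote by $P_\tau$ the group $P$ with the left invariant complex structure induced by (1.3). Put $\mathsf X_j=\partial/\partial a_j$ and $\mathsf Y_l=\partial/\partial b_l+2a_l\,\partial/\partial c$. The Cauchy–Riemann operators of $P_\tau$ are
$$
\frac{\partial}{\partial c}+i\frac{\partial}{\partial u},\qquad \mathsf X_j-\sum_l\tau_{jl}\mathsf Y_l\quad(1\leq j\leq r). \tag{1.4}
$$
*The first operator does not depend on $\tau$.* We write $\Lambda_\tau$ for the span of the others, with constant complex coefficients.

**Lemma 1.5.** *Every sequence $\tau_j\in\mathfrak H_r$ has a subsequence which either converges in $\mathfrak H_r$, or for which $\Lambda_{\tau_j}$ converges to a subspace containing a nonzero real vector.*

*Proof.* Give the span of the $\mathsf X_j,\mathsf Y_l$ the symplectic form $\sigma$ defined by the bracket, with a suitable sign. The $\Lambda_\tau$ are exactly the Lagrangian subspaces on which $i\sigma(v,\bar v)$ is positive definite. A limit $\Lambda$ is Lagrangian and semidefinite. If it is not definite, it contains $v\neq0$ with $\sigma(\Lambda,\bar v)=0$. Then $\bar v\in\Lambda$, so $\operatorname{Re}v$ and $\operatorname{Im}v$ belong to $\Lambda$. ∎

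By Korányi's theorem, a bounded holomorphic function on the ball has admissible limits at almost every boundary point [Ru, Chapter 5]. The curves $t\mapsto T\delta_tg(0,i)$ approach $T(0,0)\in\partial\mathcal D_\tau$ admissibly as $t\to0$. We may therefore state the theorem as follows.

**Lemma 1.6.** *Let $h$ be bounded and holomorphic on $P_\tau$. For almost every $T\in N$ there is a number $h^*(T)$ such that $h(T\delta_tg)\to h^*(T)$ as $t\to0$, for every $g\in P$.*

## 2. The model along a Levi leaf

Let $M$ be the boundary of $\Omega$ near $p$. At least one side of $M$ lies in $\Omega$. We denote it by $U^+=\{\rho<0\}$. Since $\Omega$ is pseudoconvex, the Levi form of $\rho$ is positive semidefinite. The bundle $\mathfrak N$ is tangent to a foliation of $M$ by complex manifolds of dimension $k$ [E, Proposition 1.15].

**Proposition 2.1.** *There are holomorphic coordinates $(\zeta,z,w)\in\mathbb C^k\times\mathbb C^r\times\mathbb C$ centered at $p$, with $\zeta$ an affine function on $\mathbb C^n$, and a holomorphic map $\tau(\zeta)\in\mathfrak H_r$, with the following properties. The leaf through $p$ is $\{z=w=0\}$, the side $U^+$ is given by*
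$$
\operatorname{Im}w>Q_{\tau(\zeta)}(z)+O(|z|^3+|z||w|+|w|^2), \tag{2.2}
$$
*and $\dim\ker d\tau(0)=\nu(p)$.*

*Proof.* Put $\omega=-2i\partial\rho$. Its restriction $\theta$ to $M$ is real. By the Pfaff–Darboux theorem, after multiplying $\rho$ by a positive function, we have
$$
\theta=dc-2a^tdb. \tag{2.3}
$$
Here $(a,b,c):M\to\mathbb R^{2r+1}$ is a submersion which vanishes at $p$, and its level sets are the leaves.

The coefficients $\omega_j$ of $\omega=\sum\omega_jdZ_j$ are holomorphic along the leaves. Indeed, let $\bar L$ be a $(0,1)$-vector tangent to a leaf. The $(1,0)$-form $\bar L\,\lrcorner\,d\omega=\sum(\bar L\omega_j)dZ_j$ vanishes on $TM$ by (2.3), and is therefore zero.

Choose affine coordinates $(\zeta,Z')$ centered at $p$ such that the leaf through $p$ is a graph $Z'=\chi(\zeta)$. Then $(\zeta,a,b,c)$ are coordinates on $M$. Take $(z,w)$ linear in $Z'-\chi(\zeta)$, with coefficients holomorphic in $\zeta$, so that $\omega=dw$ along this leaf.

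Assign weight 1 to $a,b$ and weight 2 to $c$, and write $O(m)$ for terms of weight at least $m$. On $M$ we have
$$
z=\alpha a+\beta b+O(2),\qquad w=c+q(a,b)+O(3),
$$
where $q$ is a quadratic form and all coefficients are holomorphic in $\zeta$. The vectors $\partial/\partial b_l$ span a Lagrangian subspace of the complex tangent space modulo the Levi nullspace. The Levi form is definite on this quotient, so the subspace is totally real and $\beta$ is invertible.

Replace $z$ by $\beta^{-1}z$, and put $\tau=\beta^{-1}\alpha$. After subtracting from $w$ a quadratic form in $z$, with coefficients holomorphic in $\zeta$, we may assume that $q(0,b)=0$. Thus $q=a^tCa+a^tC'b$, with $C$ symmetric.

On a slice $\zeta=\text{const}$ we have $\omega=(1+O(1))dw+(Aa+A'b+O(2))^tdz$ for certain matrices $A,A'$. The terms of weight 2 in (2.3) give
$$
dq+(Aa+A'b)^t(\tau\,da+db)=-2a^tdb .
$$
Comparing coefficients of $db$, we get $A'=0$ and $A^t=-2I-C'$. The coefficients of $da$ then give $C'=0$ and $C=\tau$. So $\tau$ is symmetric, and on $M$
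$$
z=\tau a+b+O(2),\qquad w=c+a^t\tau a+O(3).
$$
The map $(a,b)\mapsto\tau a+b$ is bijective, so $\operatorname{Im}\tau$ is invertible. Since $d\rho=-d\operatorname{Im}w$ along the leaf, we obtain (2.2). Pseudoconvexity gives $\operatorname{Im}\tau>0$.

Finally, $\mathfrak N$ is spanned by the $\partial/\partial\zeta_m$. The bundle $T^{0,1}M$ is spanned by the $\partial/\partial\bar\zeta_m$ and by fields $\bar L_j=\mathsf X_j-\sum_l\hat\tau_{jl}\mathsf Y_l$, where $\hat\tau=\tau$ on the leaf through $p$. Since $[\mathsf X_i,\mathsf Y_l]=2\delta_{il}\,\partial/\partial c$, we find that
$$
\psi_3(\bar L_i,\bar L_j,\partial/\partial\zeta_m)=2\,\partial\tau_{ij}/\partial\zeta_m
$$
on this leaf. The other components of $\psi_3$ vanish [E, Proposition 1.11]. This proves the last assertion. ∎

Let $B\subset\mathbb C^k$ be a small ball about $0$. Put $\hat D=\mathcal D(B,\tau)$ and $o=(0,0,i)$, and let $\operatorname{pr}:\hat D\to B$ be the projection. With $w'=w+\frac i2z^t(\operatorname{Im}\tau(0))^{-1}z$ and a small $\kappa>0$, define
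$$
V=\{(z,w):\operatorname{Im}w'+\tfrac12|w'|>\kappa|z|^2\}. \tag{2.4}
$$
If $B$ and $\eta>0$ are small enough, then $B\times V$ contains $\hat D$. It also contains the part of $U^+$ lying in the coordinate neighborhood $U_0=\{\zeta\in B,\ |(z,w)|<\eta\}$.

The set $V$ is invariant under the $\delta_t$. On $V$, the function $w'$ takes values in a sector of angle $4\pi/3$, and $|z|^2\leq 2|w'|/\kappa$. This has two consequences for holomorphic maps defined on a connected manifold. A sequence of maps into $V$ which take the value $(0,i)$ at a convergent sequence of points is locally bounded. A map into $\bar V$ which takes the value $(0,0)$ is constant.

**Definition 2.5.** A holomorphic map $s:\hat D\to\Omega$ is a *model embedding* if there is a holomorphic map $\pi:\Omega\to\mathbb C^k$, with $|\pi|\leq\sup_\Omega|\zeta|$, such that $\pi\circ s=\operatorname{pr}$ and $s$ is a biholomorphism onto a connected component of $\pi^{-1}(B)$.

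The set $\mathcal T$ of model embeddings is invariant under $s\mapsto\gamma sg:=\gamma\circ s\circ g$, for $\gamma\in\Gamma$ and $g\in P$.

**Proposition 2.6.** *The set $\mathcal T$ is nonempty, and it is closed in the space of holomorphic maps $\hat D\to\Omega$.*

*Proof.* Let $t_j\to0$, and choose $\gamma_j\in\Gamma$ which maps the point $(0,0,it_j^2)\in U^+$ into $K$. By (2.2), the maps $s_j=\gamma_j\circ\delta_{t_j}$ are defined on any compact subset of $\hat D$ for large $j$. After passing to a subsequence, they converge to some $s:\hat D\to\Omega$ by tautness, and $\gamma_j^{-1}$ converges to some $h:\Omega\to\bar\Omega$.

We have $h(s(\zeta,z,w))=(\zeta,0,0)$. Hence $\pi=\zeta\circ h$ satisfies $\pi\circ s=\operatorname{pr}$. Let $W$ be the component of $\pi^{-1}(B)$ containing $s(\hat D)$.

For large $j$, $\gamma_j^{-1}$ maps a fixed connected neighborhood of $s(o)$ into $U_0\cap U^+$. Thus $(z,w)\circ h$ takes values in $\bar V$ there, and so it vanishes there. In other words, $Z'\circ h=\chi\circ\pi$ near $s(o)$, and therefore on all of $W$.

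It follows that $\gamma_j^{-1}$ maps any connected open set $W'\Subset W$ containing $s(o)$ into $U_0\cap U^+$, for large $j$. The maps $G_j=\delta_{1/t_j}\circ\gamma_j^{-1}:W'\to B\times V$ are injective, and $G_j(s_j(o))=o$. They are locally bounded, so a subsequence converges to a holomorphic map $G$ on $W$. It satisfies
$$
G\circ s=\mathrm{id},\qquad \zeta\circ G=\pi,\qquad \operatorname{Im}w\geq Q_{\tau(\zeta)}(z)\ \text{ on } G(W).
$$
By Hurwitz's theorem, $G$ is injective. It is therefore open, and $G(W)\subset\hat D$. From $G\circ s\circ G=G$ we get $s\circ G=\mathrm{id}$. Thus $s\in\mathcal T$.

For closedness, let $s_j\in\mathcal T$ converge to $s$. We may assume that the corresponding maps $\pi_j$ converge to some $\pi$. Define $W$ as before. Each $W'$ as above lies in $s_j(\hat D)$ for large $j$, and the preceding argument applies to $G_j=s_j^{-1}$. ∎

If $k=0$, then $s(\hat D)=\Omega$ and Theorem 2 is proved. From now on we assume that $k\geq1$.

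## 3. Deformations of the fibers

The set $\{s\in\mathcal T:s(o)\in K\}$ is compact, and it meets every nonempty invariant subset of $\mathcal T$. By Zorn's lemma, there is a minimal nonempty closed subset $\mathcal S\subset\mathcal T$ invariant under $\Gamma$ and $P$. With $\mathcal S_K=\{s\in\mathcal S:s(o)\in K\}$, we have
$$
\mathcal S_K\text{ is compact},\qquad \Gamma\mathcal S_K=\mathcal S,\qquad \Gamma sP\text{ is dense in }\mathcal S\text{ for every }s\in\mathcal S. \tag{3.1}
$$

Call a continuous map $\phi:\mathcal S\to\Omega$ *equivariant* if $\phi(\gamma s)=\gamma\phi(s)$. For such a map, put $\phi_s(g)=\phi(sg)$, $g\in P$.

**Definition 3.2.** $\mathcal M$ is the set of equivariant maps $\phi$ for which there is $\tau\in\mathfrak H_r$ such that $\phi_s:P_\tau\to\Omega$ is holomorphic for every $s\in\mathcal S$.

For example, the maps
$$
\phi^\zeta(s)=s(\zeta,0,i),\qquad\zeta\in B, \tag{3.3}
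$$
belong to $\mathcal M$, with $\tau=\tau(\zeta)$. We will enlarge this family until it sweeps out $\Omega$.

**Lemma 3.4.** *If $\phi$ is equivariant, then each $\phi_s:P\to\Omega$ is proper. If $\phi\in\mathcal M$, then $\phi_s$ has finite fibers, the vector valued functions $\mathsf Y_1\phi_s,\dots,\mathsf Y_r\phi_s$ are linearly independent over $\mathbb C$, and $\tau=\tau(\phi)$ is unique.*

*Proof.* The map $\phi^0_s$ is a homeomorphism onto the closed set $s(\hat D)\cap\pi^{-1}(0)$, so it is proper. By (3.1), the Kobayashi distance between $\phi(s)$ and $\phi^0(s)$ is bounded on $\mathcal S$. Hence $\phi_s$ is proper too.

If $\phi\in\mathcal M$, the fibers of $\phi_s$ are compact analytic subsets of a ball, hence finite. So $\phi_s$ is generically an immersion. By (1.3), a nonzero combination of the $\mathsf Y_l$ has nowhere vanishing $(1,0)$-part, and so it cannot annihilate $\phi_s$. Uniqueness of $\tau$ now follows from (1.4). ∎

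Let $\mathcal A$ be the set of families $f=(f_s)_{s\in\mathcal S}$ of holomorphic functions on $\Omega$ which depend continuously on $s$ and satisfy
$$
|f_s|\leq1,\qquad f_{\gamma sg}\circ\gamma=f_s .
$$

**Lemma 3.5.** (i) *For $f\in\mathcal A$ and $\phi\in\mathcal M$, the number $f(\phi):=f_s(\phi(s))$ does not depend on $s$. In particular, $f_s\circ\phi_s\equiv f(\phi)$.*

(ii) *Let $h$ be holomorphic on $\Omega$ with $|h|\leq1$, and suppose that $h\circ s_1$ depends only on $\zeta$ for some $s_1\in\mathcal S$. Then $h=f_{s_1}$ for some $f\in\mathcal A$.*

(iii) *Every sequence in $\mathcal A$ has a subsequence $f^j$ such that, for some $f\in\mathcal A$ and every $s$, $f^j_s\to f_s$ locally uniformly.*

*Proof.* (i) The function $f_s(\phi(s))$ is continuous and $\Gamma$-invariant, so its modulus attains a maximum at some $s_1$. It is holomorphic along $s_1P$, and hence constant on the dense set $\Gamma s_1P$.

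(ii) Write $h\circ s_1=h_0(\zeta)$. Consider the set of $s$ for which there is a holomorphic function $f_s$ with $|f_s|\leq1$ and $f_s\circ s=h_0(\zeta)$. This set is invariant, and it is closed by Montel's theorem. So it is all of $\mathcal S$. Since $s$ is an open map, $f_s$ is unique. Continuity and equivariance follow from uniqueness.

(iii) By (i) and (3.3), $f^j_s\circ s$ is a function of $\zeta$ alone which does not depend on $s$. Choose the subsequence so that $f^j_{s_1}$ converges for one $s_1$. Then apply (ii) and the uniqueness just noted. ∎

The next proposition shows that there are enough functions in $\mathcal A$.

**Proposition 3.6.** *For $\phi,\phi'\in\mathcal M$ and every $s\in\mathcal S$,*
$$
d(\phi(s),\phi'(s))=\sup_{f\in\mathcal A}|f(\phi)-f(\phi')|. \tag{3.7}
$$

*Proof.* The inequality $\geq$ is clear. For the other, fix $s$, a number $\epsilon>0$, and a holomorphic function $h$ with $|h|\leq1$. Put $v=h\circ\phi_s-h\circ\phi'_s$. By Lemma 1.6, applied to each term, $v$ has boundary values $v^*$ almost everywhere on $N$.

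Although $\tau(\phi)$ and $\tau(\phi')$ may differ, $v$ is holomorphic in $c+iu$ for fixed $(a,b)$, by (1.4). Suppose that $|v^*|\leq m$ almost everywhere. Fubini's theorem and the Poisson formula on the half-plane give $|v|\leq m$ for almost every $(a,b)$. By continuity, $|v|\leq m$ on $P$. It follows that
$$
|v^*(T)|>|h(\phi(s))-h(\phi'(s))|-\epsilon \tag{3.8}
$$
for all $T$ in a set of positive measure.

Let $\mathcal C$ consist of $\phi$, $\phi'$, and the $\phi^\zeta$ for $\zeta$ in a countable dense subset of $B$. Choose $T$ satisfying (3.8) such that the conclusion of Lemma 1.6 holds at $T$ for all the functions $h\circ\psi_s$, $\psi\in\mathcal C$. By (3.1) and Montel's theorem, there are $t_j\to0$ and $\gamma_j\in\Gamma$ such that
$$
\gamma_jsT\delta_{t_j}\to s_1\in\mathcal S,\qquad h\circ\gamma_j^{-1}\to h_1 .
$$
For $\psi\in\mathcal C$ and $g\in P$, we obtain
$$
h_1(\psi(s_1g))=\lim_j h(\psi(sT\delta_{t_j}g))=(h\circ\psi_s)^*(T).
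$$
Taking $\psi=\phi^\zeta$, we see that $h_1\circ s_1$ depends only on $\zeta$. Thus $h_1=f_{s_1}$ for some $f\in\mathcal A$. Taking $\psi=\phi$ and $\psi=\phi'$, we get $f(\phi)-f(\phi')=v^*(T)$. Now (3.8) proves the proposition. ∎

We denote the quantity (3.7) by $d(\phi,\phi')$. It is a metric on $\mathcal M$.

**Lemma 3.9.** *The space $\mathcal M$ is complete, and $\tau:\mathcal M\to\mathfrak H_r$ is continuous.*

*Proof.* A Cauchy sequence $\phi^j$ converges uniformly to an equivariant map $\phi$. Apply Lemma 1.5 to $\tau(\phi^j)$, and let $\Lambda$ be the limiting subspace. In the sense of distributions, the $\mathbb C^n$-valued functions $\phi_s$ are annihilated by $\Lambda$ and by $\partial/\partial c+i\,\partial/\partial u$.

If $\Lambda$ contained a nonzero real vector, then $\phi_s$ would be constant on its integral curves. These are unbounded, which contradicts Lemma 3.4. So $\Lambda=\Lambda_\tau$ with $\tau\in\mathfrak H_r$, and $\phi\in\mathcal M$. The argument applies to every subsequence and $\tau(\phi)$ is unique, so $\tau(\phi^j)\to\tau(\phi)$. ∎

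## 4. Continuation of the model

**Definition 4.1.** Let $O\subset\mathbb C^k$ be open. A family $\phi^\lambda\in\mathcal M$, $\lambda\in O$, is *regular* if $\tau(\lambda):=\tau(\phi^\lambda)$ is holomorphic and, for every $s\in\mathcal S$, the map
$$
F_s:\mathcal D(O,\tau)\to\Omega,\qquad F_s(g(\lambda,0,i))=\phi^\lambda(sg),
$$
is locally biholomorphic. We denote by $Y\subset\mathcal M$ the set of all members of regular families.

The family (3.3) is regular, with $F_s=s$. Our goal is to prove that $Y$ is closed. We first show that no degeneration occurs in the limit. For $f=(f_1,\dots,f_k)\in\mathcal A^k$, we regard $f_s$ as a map $\Omega\to\mathbb C^k$.

**Lemma 4.2.** *Let $\phi$ be in the closure of $Y$. There is $f\in\mathcal A^k$ such that $df_s$ has rank $k$ at $\phi(s)$ for every $s$. Moreover, each $\phi_s$ is a closed holomorphic embedding of $P_{\tau(\phi)}$ in $\Omega$.*

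*Proof.* Suppose first that $\phi=\phi^{\lambda_0}$ belongs to a regular family. For $e\in\mathbb C^k$, let $v_e(s)$ be the derivative of $\phi^\lambda(s)$ at $\lambda_0$ in the direction $e$. It is nonzero if $e\neq0$.

For $f\in\mathcal A$, the function $f(\phi^\lambda)$ is holomorphic and bounded by 1. Its derivative $df_s(v_e(s))$ does not depend on $s$. Apply (3.7) to $\phi^{\lambda_0}$ and $\phi^{\lambda_0+\epsilon e}$, divide by $\epsilon$, and let $\epsilon\to0$. The Cauchy estimates make the difference quotients converge uniformly in $f$ and $h$. We obtain
$$
\|v_e(s)\|=\sup_{f\in\mathcal A}|df_s(v_e(s))|,
$$
and this defines a norm on $\mathbb C^k$ which is independent of $s$.

Choose successively unit vectors $e_j$ and elements $f_j\in\mathcal A$ such that $df_i(v_{e_j})=0$ for $i<j$ and $|df_j(v_{e_j})|\geq\frac12$. Then, for all $s$,
$$
\|v_{e_j}(s)\|=1,\qquad\bigl|\det\bigl(df_{i,s}(v_{e_j}(s))\bigr)\bigr|\geq2^{-k}. \tag{4.3}
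$$

Now let $\phi^j\in Y$ converge to $\phi$, and let $f^j\in\mathcal A^k$ be chosen for $\phi^j$ as above. By Lemma 3.5(iii), we may assume that $f^j\to f$. The bounds (4.3) are independent of $j$, so $df_s$ has rank $k$ at $\phi(s)$ for every $s$. Since $f_{sg}=f_s$, it has rank $k$ along all of $\phi_s(P)$.

Use (1.3) to regard $\phi^j_s$ and $\phi_s$ as holomorphic maps on $\mathcal D_{\tau(\phi^j)}$ and $\mathcal D_{\tau(\phi)}$. By Lemma 3.9, $\phi_s^j\to\phi_s$ locally uniformly on the latter domain. Given a point $\xi$ of it, choose a linear map $\ell:\mathbb C^n\to\mathbb C^{r+1}$ such that $(\ell,f_s)$ are coordinates near $\phi_s(\xi)$.

The map $\phi^j_s$ is an immersion into a level set of $f^j_s$. Hence, for large $j$, the Jacobian of $\ell\circ\phi^j_s$ has no zeros in a fixed neighborhood of $\xi$. The limit $\ell\circ\phi_s$ has discrete fibers near $\xi$ by Lemma 3.4, so its Jacobian is not identically zero. By Hurwitz's theorem, this Jacobian does not vanish at $\xi$.

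Thus $\phi_s$ is a proper local biholomorphism into the regular part of the level set $\{f_s=f(\phi)\}$. It is therefore a finite covering of a component of that manifold. Its deck group is a finite group of automorphisms of the ball which acts freely. Such a group has a fixed point, so it is trivial. ∎

Fix $s_0\in\mathcal S$. The next lemma is the main step. Its proof uses the fact that averaging over a large circle contracts bounded vector fields on the ball.

**Lemma 4.4.** *Let $\phi$ and $f$ be as in Lemma 4.2, and put $\lambda_0=f(\phi)$. There are $\epsilon>0$, a ball $B'$ about $\lambda_0$, and holomorphic maps $B'\ni\lambda\mapsto\psi^\lambda(g)\in\Omega$, $g\in P$, with the following properties.*

(i) $f_{s_0}(\psi^\lambda(g))=\lambda$ *and* $d(\psi^\lambda(g),\phi(s_0g))\leq\epsilon_0$.

(ii) *If $\phi'\in\mathcal M$ and $d(\phi,\phi')<\epsilon$, then $f(\phi')\in B'$ and $\phi'(s_0g)=\psi^{f(\phi')}(g)$ for all $g\in P$.*

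*Proof.* Identify $P_{\tau(\phi)}$ with $\mathbb B$ as in §1. Then $P$ acts on $\mathbb B$, and $\phi_s$ becomes an embedding $\Phi_s:\mathbb B\to\Omega$ with $\Phi_{\gamma sg}=\gamma\circ\Phi_s\circ g$.

Choose $\varrho<1$ with $\sqrt{1-\varrho^2}\leq\frac14$. For real $\vartheta$, let $h_\vartheta=T_{0,0,c}\delta_t$ be the element of $P$ with $h_\vartheta(0)=(0,\varrho e^{i\vartheta})$. The usual formula for automorphisms of the ball gives
$$
\|dh_\vartheta(0)\|\leq\sqrt{1-\varrho^2}\leq\tfrac14 \tag{4.5}
$$
in the Euclidean operator norm. Every $\phi'\in\mathcal M$ is holomorphic in $c+iu$, whatever the value of $\tau(\phi')$. Hence, for every holomorphic map $R$ on $\Omega$ and every $s$,
$$
R(\phi'(s))=\frac1{2\pi}\int_0^{2\pi}R(\phi'(sh_\vartheta))\,d\vartheta. \tag{4.6}
$$

*Uniform charts.* Since $\Omega$ is Stein, Cartan's Theorem B extends $\Phi_s^{-1}$ to a holomorphic map $\Omega\to\mathbb C^{r+1}$. By continuity and compactness, we can cover $\mathcal S_K$ by finitely many relatively compact open sets $\mathcal U_i\subset\mathcal S$, with holomorphic maps $R^i:\Omega\to\mathbb C^{r+1}$ such that
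$$
\|d(R^i\circ\Phi_s)(\xi)-I\|\leq\tfrac14\qquad(s\in\bar{\mathcal U}_i,\ |\xi|\leq\varrho). \tag{4.7}
$$
For each $g\in P$, choose $i$ and $\gamma$ with $\gamma s_0g\in\mathcal U_i$, and put $R_g=R^i\circ\gamma$. The choice can be made constant on the members of a countable Borel partition of $P$.

The maps $R_g$ are bounded, uniformly in $g$ and $\vartheta$, on the $\epsilon_0$-balls about $\phi(s_0g)$ and $\phi(s_0gh_\vartheta)$. Indeed, $\gamma$ carries these balls into a fixed compact set.

For $s\in\bar{\mathcal U}_i$, the differential of $(R^i,f_s)$ at $\phi(s)$ is invertible, because $\ker df_s$ is the image of $d\Phi_s(0)$ and (4.7) holds. By compactness, the inverse function theorem applies with uniform constants. Thus
$$
x\mapsto\bigl(R_g(x)-R_g(\phi(s_0g)),\ f_{s_0}(x)\bigr)
$$
has a local inverse $E_g(\xi,\lambda)$, defined on a neighborhood of $(0,\lambda_0)$ which is independent of $g$. Its image lies in the $\epsilon_0$-ball about $\phi(s_0g)$ and contains a concentric ball of fixed radius.

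*The fixed point equation.* Let $\mathcal E$ be the Banach space of bounded Borel maps $\xi:P\to\mathbb C^{r+1}$, with the supremum norm. For $(\xi,\lambda)$ near $(0,\lambda_0)$, define
$$
\Theta(\xi,\lambda)(g)=\frac1{2\pi}\int_0^{2\pi}R_g\bigl(E_{gh_\vartheta}(\xi(gh_\vartheta),\lambda)\bigr)\,d\vartheta-R_g(\phi(s_0g)).
$$
By the uniform bounds above and the Cauchy estimates, $\Theta$ is a holomorphic map with values in $\mathcal E$. By (4.6), $\Theta(0,\lambda_0)=0$.

For $h=h_\vartheta$, the derivative of $R_g\circ E_{gh}$ with respect to $\xi$ at $(0,\lambda_0)$ is
$$
d(R_g\circ\Phi_{s_0g})(h(0))\circ dh(0)\circ\bigl[d(R_{gh}\circ\Phi_{s_0gh})(0)\bigr]^{-1}.
$$
By (4.5) and (4.7), its norm is at most $\frac54\cdot\frac14\cdot\frac43<\frac12$. The implicit function theorem now gives a ball $B'$ about $\lambda_0$ such that, for $\lambda\in B'$, the equation $\xi=\Theta(\xi,\lambda)$ has a unique solution $\xi^\lambda$ in a fixed neighborhood of $0$. This solution is holomorphic in $\lambda$. Put $\psi^\lambda(g)=E_g(\xi^\lambda(g),\lambda)$. Then (i) holds.

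Finally, let $\phi'\in\mathcal M$ be close to $\phi$. By Proposition 3.6, $\phi'(s_0g)$ is close to $\phi(s_0g)$ uniformly in $g$. By Lemma 3.5(i), we therefore have $\phi'(s_0g)=E_g(\xi'(g),f(\phi'))$ for a small $\xi'\in\mathcal E$. Equation (4.6) says that $\xi'=\Theta(\xi',f(\phi'))$. Uniqueness gives (ii). ∎

**Proposition 4.8.** *Every point $\phi$ in the closure of $Y$ has a neighborhood in $\mathcal M$ which is a regular family, parametrized by the values of some $f\in\mathcal A^k$. In particular, $Y$ is open and closed in $\mathcal M$.*

*Proof.* We use the notation of Lemma 4.4. By part (ii) of that lemma and Proposition 3.6, $f$ is injective on the $\epsilon$-ball about $\phi$ in $\mathcal M$. This ball contains a regular family, which we may take to be injective. On its parameter space, $f$ is an injective holomorphic map to $\mathbb C^k$, and hence a biholomorphism onto an open set $O\subset B'$. After reparametrization, we have a regular family $\phi^\lambda$, $\lambda\in O$, with
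$$
\phi^\lambda(s_0g)=\psi^\lambda(g).
$$

We extend this family to $B'$. Given $s\in\mathcal S$, write $s=\lim\gamma_js_0g_j$. For large $j$, the maps $\lambda\mapsto\gamma_j\psi^\lambda(g_j)$ send $B'$ into the compact ball of radius $2\epsilon_0$ about $\phi(s)$. On $O$ they converge to $\phi^\lambda(s)$. By Vitali's theorem, $\lambda\mapsto\phi^\lambda(s)$ extends holomorphically to $B'$, with values within $\epsilon_0$ of $\phi(s)$.

By Vitali's theorem again, the extension is jointly continuous in $(\lambda,s)$. By the identity theorem, it is equivariant and satisfies $f_s(\phi^\lambda(s))=\lambda$ and $\phi^\lambda(s_0g)=\psi^\lambda(g)$. Lemma 4.4(ii) and (3.1) then show that $\phi^{\lambda_0}=\phi$, and that every $\phi'\in\mathcal M$ near $\phi$ equals $\phi^{f(\phi')}$.

Next we extend $\tau$. By Lemma 3.4, there are vector valued test functions $\chi_1,\dots,\chi_r$ on $P$ such that the matrix $\langle\mathsf Y_l\phi^\lambda_{s_0},\chi_m\rangle$ is invertible at $\lambda=\lambda_0$. Its entries are holomorphic on $B'$. The equations
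$$
\langle\mathsf X_j\phi^\lambda_{s_0},\chi_m\rangle=\sum_l\tau_{jl}(\lambda)\,\langle\mathsf Y_l\phi^\lambda_{s_0},\chi_m\rangle
$$
therefore define a meromorphic matrix $\tau(\lambda)$ on $B'$. It is holomorphic near $\lambda_0$, equals $\tau(\phi)$ at $\lambda_0$, and agrees with $\tau(\phi^\lambda)$ on a dense open subset of $O$.

By the identity theorem, $\tau(\lambda)$ is symmetric, and the operators (1.4) with this value of $\tau$ annihilate every $\phi^\lambda_s$ in the sense of distributions. Shrink $B'$ so that $\tau$ is holomorphic and $\operatorname{Im}\tau>0$. Then $\phi^\lambda\in\mathcal M$ for all $\lambda\in B'$.

In the coordinates $(\lambda,g)$ on $\mathcal D(B',\tau)$, the Cauchy–Riemann operators are the $\partial/\partial\bar\lambda_m$ together with (1.4). Hence the maps $F_s$ of Definition 4.1 are holomorphic. The Jacobian of $F_s$ at $(\lambda_0,0,i)$ is nonzero, because $\phi_s$ is an immersion and $f_s\circ F_s=\lambda$.

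After shrinking $B'$ once more, the Jacobian is nonzero at $(\lambda,0,i)$ for all $\lambda\in B'$ and all $s$ in the compact set $\mathcal S_K$. Since $F_{\gamma sg}=\gamma\circ F_s\circ g$, it is nonzero everywhere, for every $s$. So the family is regular. ∎

*Proof of Theorem 2.* The functions in $\mathcal A$ are holomorphic along regular families. Hence the charts of Proposition 4.8 make $Y$ a complex manifold of dimension $k$, and $\tau$ is holomorphic on $Y$. The map
$$
F:\mathcal D(Y,\tau)\to\Omega,\qquad F(g(\phi,0,i))=\phi(s_0g),
$$
is locally biholomorphic. By Lemma 3.5(i) and Proposition 3.6,
$$
d(\phi,\phi')\leq d(\phi(s_0g),\phi'(s_0g'))\qquad(g,g'\in P). \tag{4.9}
$$
Together with Lemma 4.2, this shows that $F$ is injective.

Suppose that $\phi^j(s_0g_j)\to x\in\Omega$, with $\phi^j\in Y$. By (4.9), the $\phi^j$ form a Cauchy sequence. By Lemma 3.9 and Proposition 4.8, they converge to some $\phi\in Y$. Then $\phi(s_0g_j)\to x$. Since $\phi_{s_0}$ is proper, $x$ lies in its image.

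So the image of $F$ is open and closed, and $F$ is a biholomorphism onto $\Omega$. In particular, $Y$ is connected. The family (3.3) is a chart of $Y$ near $y_0=\phi^0$, and in this chart $\tau$ is the map of Proposition 2.1. Hence $\dim\ker d\tau(y_0)=\nu(p)$. ∎

## 5. The symmetric factor

We use the following theorem of Frankel [F2], which builds on work of Nadel [N].

**Theorem 5.1.** *Let $X$ be a compact complex manifold with $c_1(X)<0$. Then a finite cover of $X$ is biholomorphic to $X_1\times X_2$, where $X_1$ is locally symmetric and the universal cover of $X_2$ has a discrete automorphism group.*

We also use two classical facts. By H. Cartan's theorem, the identity component of the automorphism group of a product of hyperbolic manifolds acts factorwise [Ko]. By Borel's density theorem [B], if $G$ is a connected semisimple group without compact factors, then a subspace of its Lie algebra which is invariant under a lattice is an ideal.

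**Lemma 5.2.** *In the situation of Theorem 2, suppose that $\Omega\cong D\times\Omega_1$, where $P$ acts only on the first factor. Then $\dim D\geq r+1$ and $\dim\Omega_1\leq\nu(p)$.*

*Proof.* The $P$-orbits are the fibers of $\mathcal D(Y,\tau)\to Y$. They have dimension $r+1$ and are tangent to $D$. This gives the first inequality, and shows that $T\Omega_1$ injects into $TY$.

By (1.2), the action of $N$ is generated by the holomorphic vector fields
$$
\frac{\partial}{\partial w},\qquad\frac{\partial}{\partial z_l},\qquad\sum_l\tau_{jl}\frac{\partial}{\partial z_l}+2z_j\frac{\partial}{\partial w}.
$$
All of these come from $D$, and the first $r+1$ are everywhere independent. So the coefficients $\tau_{jl}$ are functions on $D$. At a point over $y_0$, the space $T\Omega_1$ therefore injects into $\ker d\tau(y_0)$. ∎

*Proof of Theorem 1.* After moving the smooth boundary point slightly if necessary, we may assume that it is Levi uniform. By Theorem 2, $P$ acts on $\Omega$.

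Let $X$ be the compact quotient. The Bergman kernel of $\Omega$ shows that $c_1(X)<0$. By Theorem 5.1, the universal cover $\tilde\Omega$ is a product $D_0\times\Omega'$, where $D_0$ is a bounded symmetric domain and $\operatorname{Aut}(\Omega')$ is discrete. The identity component $G$ of $\operatorname{Aut}(\tilde\Omega)$ is that of $\operatorname{Aut}(D_0)$, and $\pi_1(X)\cap G$ contains a lattice in $G$.

The deck group $\Pi$ of $\tilde\Omega\to\Omega$ is normal in $\pi_1(X)$. Hence the subspace $\mathfrak z$ of the Lie algebra of $G$ fixed by $\Pi$ is invariant under this lattice, and so it is an ideal. Thus $D_0=D\times D'$, where $\mathfrak z$ is the Lie algebra of $\operatorname{Aut}(D)$.

The action of $P$ lifts to $\tilde\Omega$ and commutes with $\Pi$. Therefore $P$ acts only on the factor $D$.

Every element of $\Pi$ commutes with the geodesic symmetries of $D$, and so preserves their fixed sets $\{x\}\times D'\times\Omega'$. It also commutes with a transitive group of automorphisms of $D$. Hence it acts only on $D'\times\Omega'$. We conclude that $\Omega\cong D\times\Omega_1$, with $\Omega_1=(D'\times\Omega')/\Pi$. Lemma 5.2 completes the proof. ∎

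*Proof of Corollary 3.* Part (i) follows from Theorem 2 and (1.2). Part (ii) is Theorem 2 in the cases $r=1$ and $r=0$.

In (iii), $\Omega$ is symmetric by Theorem 1. It is therefore $\mathfrak H_2$, the ball, or a product with a disc factor. We exclude the last two possibilities.

Suppose that there is a disc factor. Nilpotent subalgebras of $\mathfrak{sl}_2(\mathbb R)$ are abelian, so the center $[N,N]$ of $N$ acts trivially on this factor. The projection to the disc is then a bounded holomorphic function independent of $w$. By Liouville's theorem it is independent of $z$ as well. So $P$ acts trivially on the disc, and Lemma 5.2 contradicts $\nu(p)=0$.

Suppose that $\Omega$ is the ball. Then $Y$ is a disc, and the fixed set of the automorphism $(y,z,w)\mapsto(y,-z,w)$ is a bidisc. This is impossible, since fixed sets of automorphisms of a ball are balls. ∎

## 6. Concluding remarks

Smoothness of the boundary was used only in §2, to produce one model embedding. The arguments of §§3–4 use only its existence and the compactness of $\Omega/\operatorname{Aut}(\Omega)$. We do not know whether one boundary point of class $C^2$ suffices, as it does in the strictly pseudoconvex case.

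Compactness enters both through the recurrence (3.1) and through the uniform charts of Lemma 4.4. We have not treated quotients of finite volume.

Finally, Theorem 1 gives no information about $\Omega_1$ beyond its dimension. By Example 0.3.2, further information would require a hypothesis on other parts of the boundary.
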